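\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varep silon}
\renewcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\wh}{\widehat}

\begin{document}

\title[Limit shape and cutoff for FA-1f]{Limit shape and cutoff for the one-spin\\ facilitated model in higher dimensions}
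\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Kinetically constrained models; shape theorem; mixing times; cutoff}
\subjclass[2020]{60K35, 60J27}

\begin{abstract}
We study the Fredrickson--Andersen model in dimension $d\geq2$, in which a site is resampled to density $q$ whenever it has an infected neighbour. We prove that, for every $q\in(0,1)$, the region invaded by a finite infection has a deterministic convex limit shape, inside which the process is at equilibrium. On the torus of side $n$, the chain started from one infection has cutoff at a time proportional to $n$, and for $q\geq1/2$ so does the chain started from the worst state. The same results hold for the biased annihilating branching process.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Setting and main results}

Fix $d\geq2$ and $q=1-p\in(0,1)$. Let $V$ be $\Z^d$ or the torus $\T_n=(\Z/n\Z)^d$, $n\geq3$. A configuration $\eta\in\{0,1\}^V$ is identified with its set of ones, called \emph{infected} sites. For $D\subset V$, let $\chi_D(\eta)$ be the indicator of $\{\eta\cap D=\emptyset\}$. Let $\pi$ be the product Bernoulli$(q)$ measure, and let $\pi_D$ be the operator which averages the coordinates in $D$ according to $\pi$. We consider the Markov process $\{\eta_t\}_{t\geq0}$, with semigroup $P_t$, generated by
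\[
\cL g=\sum_{x\in V}c_x\,(\pi_{\{x\}}g-g),
\]
for either of the rates
\begin{equation}\label{eq:rates}
c_x=1-\chi_{\{y\,:\,y\sim x\}}\qquad\text{or}\qquad c_x=\sum_{y\sim x}\big(1-\chi_{\{y\}}\big).
\end{equation}
The first defines the one-spin facilitated Fredrickson--Andersen model (FA-1f), and the second the biased annihilating branching process (BABP). Both are reversible with respect to $\pi$, and neither is attractive.

Our first result says that there is a single deterministic front, with no infection ahead of it and equilibrium behind it.

\begin{theorem}\label{thm:shape}
For every $d\geq2$ and $q\in(0,1)$ there is a compact convex set $K\subset\R^d$, invariant under the symmetries of the lattice that fix the origin and containing the origin in its interior, with the following property. For every finite non-empty $\sigma\subset\Z^d$ and every $\eps\in(0,1)$,
\[
\lim_{t\to\infty}\PP_\sigma\big(\eta_t\subset(1+\eps)tK\big)=1,
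\]
and the total-variation distance between the marginals of $\PP_\sigma(\eta_t\in\cdot)$ and of $\pi$ on $\Z^d\cap(1-\eps)tK$ tends to $0$ as $t\to\infty$.
\end{theorem}

On $\T_n$, the chain is irreducible on non-empty configurations, with stationary law $\pi(\,\cdot\mid\eta\neq\emptyset)$. Let $\dd_\sigma(t)$ be the total-variation distance between this law and $\PP_\sigma(\eta_t\in\cdot)$. Put $\dd(t)=\max_{\sigma\neq\emptyset}\dd_\sigma(t)$ and
\[
t_\star=\inf\big\{t>0,\ (\tfrac12,\dots,\tfrac12)\in tK\big\}.
\]

\begin{theorem}\label{thm:cutoff}
For every $d\geq2$, $q\in(0,1)$ and $\eps\in(0,1)$,
\[
\lim_{n\to\infty}\dd_{\{0\}}\big((1-\eps)t_\star n\big)=1\qquad\text{and}\qquad\lim_{n\to\infty}\dd_{\{0\}}\big((1+\eps)t_\star n\big)=0.
\]
If $q\geq1/2$, the same two limits hold with $\dd$ in place of $\dd_{\{0\}}$.
\end{theorem}

We do not obtain almost sure convergence in Theorem~\ref{thm:shape}, nor the size of the cutoff window. For $q<1/2$, Proposition~\ref{prop:refresh} bounds the worst-case mixing time by $O(n)$, but we do not prove that a single infection is asymptotically the worst start.

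\subsection*{Motivation and related work}

FA-1f was introduced in \cite{FA} as a model of the glass transition, and BABP was studied in \cite{BDD,NS}. Out of equilibrium, the lack of monotonicity is a serious obstacle. Convergence of FA-1f to $\pi$ was proved for $q>1/2$ in \cite{BCMRT}, and with an exponential rate for $q$ close to $1$ in \cite{MV}. Hartarsky and Toninelli \cite{HT} obtained a linear mixing time in boxes, again for $q$ close to $1$. Martinelli, Shapira and Toninelli \cite{MST} conjecture convergence and linear mixing at all densities.

Sharp results on the front of FA-1f are one-dimensional and require $q$ large: Blondel, Deshayes and Toninelli \cite{BDT} proved a law of large numbers and a central limit theorem, and Ertul \cite{Ertul} proved cutoff. They follow work on the East model \cite{Blondel,GLM}. The corresponding questions in higher dimensions are singled out as open in \cite[Section 4]{HT}. Progress on them has concerned \emph{oriented} models: see \cite{CM} for the multidimensional East model, \cite{Chleboun} for pre-cutoff, and the recent preprint \cite{NE} on the limit shape and cutoff of the North-East model. To our knowledge, no shape theorem and no cutoff was available for FA-1f in dimension $d\geq2$, for any $q<1$. Linear growth and convergence to $\pi$ are only tools below. Our subject is the equality of the inner and outer speeds.

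Our starting point is the paper of Ben-Hamou and Peres \cite{BHP} on the walk that adds one random bit of a binary vector to another. Up to a time change, that walk is BABP with $q=1/2$ on the complete graph, so Theorem~\ref{thm:cutoff} contains worst-case cutoff for its lattice version. Our proof resembles theirs in outline. During a burn-in period, a sparse state acquires so many ones that the constraint becomes harmless. The ones persist for much longer than is needed to relax. Finally, the chain is compared with one started from a randomized state, for which the problem reduces to a simpler statistic. In \cite{BHP} this statistic is the Hamming weight, and the burn-in time is concentrated because it is a sum of independent crossing times. Here the randomized states are ``equilibrium on $A$, empty elsewhere'', the statistic is the probability of avoiding a set, and concentration needs a different argument.

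Several other ingredients have a history. Differentiating the entropy of a finite window goes back to Holley and Stroock \cite{HS}; see also \cite{MST,MT}. Our exponential weights imitate the Davies--Gaffney argument for heat kernels \cite{Davies}. Exponential moments of the distance to the nearest infection were used in \cite{BCMRT}, and we derive them by the drift argument of \cite{Hajek}. For BABP, identity \eqref{eq:dual} below is the self-duality of Sudbury and Lloyd \cite{SL}. A closely related positivity property of FA-1f is used by G{\l}uchowski and Menz \cite{GM}, and we claim no novelty for the identity itself.

\subsection*{Outline of the paper}

In Section~\ref{sec:distance}, we show that an infection spreads at least linearly and then randomizes a whole box, conditionally on the outside. Section~\ref{sec:avoid} is the core of the paper. We first obtain restart inequalities for randomized states. For $q<1/2$ they do not allow conditioning on the past, so the usual subadditive theorems do not apply. They do give independence in space, and we use it to show that a velocity attained with non-vanishing probability is attained with high probability. Theorems~\ref{thm:shape} and~\ref{thm:cutoff} are deduced in Sections~\ref{sec:shape} and~\ref{sec:cutoff}.

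\section{The distance to the infection}\label{sec:distance}

Distances $|x-y|$ are in the supremum norm. The box $B(x,r)$ is the set of sites within distance $r$ of $x$, a point $x\in\R^d$ being first rounded to a nearest site. We write $\Lambda_R=B(0,R)$ and $\xi_z(\eta)=\min_{x\in\eta}|x-z|$. Constants $C,c>0$ depend only on $d$ and $q$ unless stated otherwise. A quantity is \emph{negligible in $r$} if it is at most $C\exp(-r^c)$.

We construct the process from Poisson clocks of rate $2d$: when the clock at $x$ rings, $x$ is resampled with probability $c_x/2d$. Counting chains of successive rings gives the usual \emph{finite speed of propagation}. There is $\bar v\geq1$ such that, for $k\geq\bar vt$, with probability at least $1-C\e^{-k}$ the value $\eta_t(y)$ is unchanged if all clocks and infections outside $B(y,k)$ are suppressed. In particular, probabilities of local events on $\Z^d$ are limits of those on $\T_n$. We therefore work on $\T_n$ until Lemma~\ref{lem:restart} is proved, with constants independent of $n$. Propositions~\ref{prop:burn} and~\ref{prop:refresh} and Lemma~\ref{lem:restart} then also hold on $\Z^d$, for finite sets and local functions. (Inequality~\eqref{eq:outer} is used only on the torus.)

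Let $f$ be a probability density with respect to $\pi$. Given a site $x$, write $f^1$ and $f^0$ for $f$ with $\eta(x)$ set to $1$ and to $0$, and put
\[
\cV_x(f)=pq\,\pi\Big[\big(\sqrt{f^1}-\sqrt{f^0}\big)^2\Big],\qquad
\cD_x(f)=pq\,\pi\Big[c_x\big(\sqrt{f^1}-\sqrt{f^0}\big)^2\Big].
\]
We often use that, for non-negative $X,Y$ and any finite measure $\mu$,
\begin{equation}\label{eq:convex}
\big(\sqrt{\mu(X)}-\sqrt{\mu(Y)}\big)^2\leq\mu\big[(\sqrt X-\sqrt Y)^2\big].
\end{equation}
We need two known inequalities. The first is the log-Sobolev inequality for product measures \cite{DSC}: for every set $\Lambda$,
\begin{equation}\label{eq:lsi}
\pi\Big[f\log\frac f{\pi_\Lambda f}\Big]\leq C\sum_{x\in\Lambda}\cV_x(f).
\end{equation}
The second is the positivity of the spectral gap of the East model \cite{AD,CMRT}. If $\eta_0,\dots,\eta_{j-1}$ are independent Bernoulli$(q)$ variables, $\eta_j=1$, and $\Var_i$ is the variance in $\eta_i$, then uniformly in $j$ and in the function $g$,
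\begin{equation}\label{eq:east}
\Var(g)\leq C\sum_{i<j}\EE\big[\eta_{i+1}\Var_i(g)\big].
\end{equation}

\begin{lemma}\label{lem:path}
For every self-avoiding nearest-neighbour path $y_0,\dots,y_k$,
\[
\cV_{y_0}(f)\leq C\sum_{i<k}\cD_{y_i}(f)+\pi\big[f\chi_{\{y_1,\dots,y_k\}}\big].
\]
\end{lemma}

\begin{proof}
We have $\cV_{y_0}(f)=\pi[\Var_{y_0}\sqrt f]$. The event that $y_1,\dots,y_k$ are all healthy contributes at most the last term. Otherwise, let $j\geq1$ be the largest index with $\eta(y_j)=1$. Its value does not depend on the sites $y_0,\dots,y_{j-1}$. Condition on all other sites and apply \eqref{eq:east} to $\sqrt f$, noting that $c_{y_i}\geq\eta(y_{i+1})$ and that $\EE[\Var_0 g]\leq\Var g$. Then sum over $j$.
\end{proof}

Now let $f$ be the density of $\eta_t$, so that $\partial_tf=\cL f$. We may assume $f>0$: otherwise mix the initial law with a small multiple of $\pi$, and remove it after integrating the differential inequalities. Let $f_\Lambda=\pi_{V\setminus\Lambda}f$ and $H(\Lambda)=\pi[f_\Lambda\log f_\Lambda]$. For integers $R\geq1$, put
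\[
H_R=H(\Lambda_R),\qquad I_R=\sum_{x\in\Lambda_{R-1}}\cD_x(f_{\Lambda_R}),\qquad J_R=\pi\Big[f\log\frac f{\pi_{\Lambda_R}f}\Big].
\]
The marginal entropy $H_R$ and the conditional entropy $J_R$ both lie in $[0,CR^d]$. By \eqref{eq:convex},
\begin{equation}\label{eq:shell}
I_{R+1}-I_R\geq\sum_{x\in\Lambda_R\setminus\Lambda_{R-1}}\cD_x(f_{\Lambda_{R+1}}).
\end{equation}

\begin{lemma}\label{lem:flux}
For every $R\geq1$,
\begin{align}
\partial_tH_R&\leq-4I_R+C\sqrt{(H_{R+1}-H_R)(I_{R+1}-I_R)},\label{eq:H}\\
\partial_tJ_R&\leq-4\sum_{x\in\Lambda_R}\cD_x(f)+16d\sum_{x\in\Lambda_{R+1}\setminus\Lambda_R}\cV_x(f).\label{eq:J}
\end{align}
\end{lemma}

\begin{proof}
Write $\Lambda=\Lambda_R$. For $x\in\Lambda$, let $u=f_\Lambda^1$, $v=f_\Lambda^0$, $a=\pi_{V\setminus\Lambda}(c_xf^1)$ and $b=\pi_{V\setminus\Lambda}(c_xf^0)$. Then
\[
\partial_tH_R=\pi[\cL f\,\log f_\Lambda]=pq\sum_{x\in\Lambda}\pi\big[(a-b)\log(v/u)\big].
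\]
If all neighbours of $x$ are in $\Lambda$, then $a=c_xu$ and $b=c_xv$. Since $(u-v)\log(u/v)\geq4(\sqrt u-\sqrt v)^2$, such sites contribute at most $-4I_R$ in total.

If $x$ has a neighbour outside $\Lambda$, then $\bar c=\pi_{V\setminus\Lambda}c_x\geq q$, and we claim that
\begin{equation}\label{eq:pointwise}
(a-b)\log(v/u)\leq C\,\big|\sqrt a-\sqrt b\big|\,\Big(\big|\sqrt a-\sqrt{\bar cu}\big|+\big|\sqrt b-\sqrt{\bar cv}\big|\Big).
\end{equation}
By symmetry it suffices to treat the case $a>b$ and $v>u$. There, \eqref{eq:pointwise} follows from
\begin{gather*}
a-b\leq2\sqrt{2du}\,\big(\sqrt a-\sqrt b\big),\qquad\log(v/u)\leq2\big(\sqrt v-\sqrt u\big)/\sqrt u,\\
\sqrt{\bar c}\,\big(\sqrt v-\sqrt u\big)\leq\big(\sqrt{\bar cv}-\sqrt b\big)+\big(\sqrt a-\sqrt{\bar cu}\big).
\end{gather*}
Let $\Lambda^x$ be $\Lambda$ together with the neighbours of $x$. In the definitions of $a$ and $b$, we may replace $f$ by $f_{\Lambda^x}$ or by $f_{\Lambda_{R+1}}$. Hence \eqref{eq:convex} gives $pq\,\pi[(\sqrt a-\sqrt b)^2]\leq\cD_x(f_{\Lambda_{R+1}})$, and also
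\[
\pi\big[(\sqrt a-\sqrt{\bar cu})^2+(\sqrt b-\sqrt{\bar cv})^2\big]\leq C\pi\big[(\sqrt{f_{\Lambda^x}}-\sqrt{f_\Lambda})^2\big]\leq C\big(H(\Lambda^x)-H(\Lambda)\big).
\]
The last step bounds the squared Hellinger distance by the relative entropy. As $\pi$ is a product measure, $H$ is an increasing supermodular set function. The sets $\Lambda^x\setminus\Lambda$ can be split into a bounded number of families of disjoint sets, so
\[
\sum_x\big(H(\Lambda^x)-H(\Lambda)\big)\leq C(H_{R+1}-H_R).
\]
The Cauchy--Schwarz inequality and \eqref{eq:shell} now give \eqref{eq:H}.

For \eqref{eq:J}, redefine $u=\pi_\Lambda f^1$, $v=\pi_\Lambda f^0$, $a=\pi_\Lambda(c_xf^1)$ and $b=\pi_\Lambda(c_xf^0)$ for $x\notin\Lambda$. In $\partial_tJ_R=\pi[\cL f\,\log(f/\pi_\Lambda f)]$, a site $x\in\Lambda$ contributes at most $-4\cD_x(f)$. By $\log y\leq y-1$, a site $x\notin\Lambda$ contributes
\[
pq\,\pi\Big[c_x\Big(f^1\log\frac{f^0u}{f^1v}+f^0\log\frac{f^1v}{f^0u}\Big)\Big]\leq pq\,\pi\Big[(u-v)\Big(\frac bv-\frac au\Big)\Big].
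\]
The right-hand side vanishes if $x$ has no neighbour in $\Lambda$. In general, suppose by symmetry that $u\geq v$, and let $\delta=\pi_\Lambda|f^1-f^0|$. Then $u-v\leq\delta$, $|a-b|\leq2d\delta$ and $b\leq2dv$, so
\[
(u-v)\Big(\frac bv-\frac au\Big)=(u-v)\Big(\frac{b-a}u+\frac{b(u-v)}{uv}\Big)\leq\frac{4d\delta^2}u.
\]
By Cauchy--Schwarz, $\delta^2\leq4u\,\pi_\Lambda[(\sqrt{f^1}-\sqrt{f^0})^2]$. This proves \eqref{eq:J}.
\end{proof}

Inequality \eqref{eq:H} implies that a box of radius $r$ at equilibrium survives for a time almost $r^2$, whatever lies outside. A much shorter time suffices to bring a larger box to equilibrium.

\begin{lemma}\label{lem:double}
There is $r_0$ such that, for each integer $r\in[r_0,n/20]$, there is an event $\cG_r$ depending only on the sites of $\Lambda_{2r}$ with the following properties. First, $\pi(\cG_r)\geq1-r^{-5}$. Second, for $\eta_0\in\cG_r$ and $t\in[r^{3/2},2r^{3/2}]$, the marginal of $\eta_t$ on $\Lambda_{4r}$ is within total-variation distance $r^{-5}$ of that of $\pi$.
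\end{lemma}

\begin{proof}
Let $L=r^{9/10}$, $\wh H_m=\sum_{j\geq0}\e^{-j/L}H_{m+j}$ and $\wh I_m=\sum_{j\geq0}\e^{-j/L}I_{m+j}$. Summation by parts gives $\sum_{j\geq0}\e^{-j/L}(H_{m+j+1}-H_{m+j})\leq2\wh H_m/L$, and likewise for $I$. By \eqref{eq:H} and Cauchy--Schwarz,
\begin{equation}\label{eq:DG}
\partial_t\wh H_m\leq-4\wh I_m+CL^{-1}\big(\wh H_m\wh I_m\big)^{1/2}\leq-3\wh I_m+CL^{-2}\wh H_m.
\end{equation}

Let $\cE$ be the event that some segment of $r$ consecutive sites of $\Lambda_r$, parallel to the first axis, is healthy. Then $\pi(\cE)\leq Cr^dp^r$. Suppose that the initial law agrees with $\pi$ on $\Lambda_{2r}$. Then $\wh H_r\leq Cr^{d+1}\e^{-r/L}$ at time $0$. By \eqref{eq:DG}, $H_r$ is negligible in $r$ for all $t\leq2r^{3/2}$, and by Pinsker's inequality so is $\PP(\eta_t\in\cE)$. Define
\[
Y(\eta)=\max_{\eta'=\eta\text{ on }\Lambda_{2r}}\int_0^{2r^{3/2}}\PP_{\eta'}(\eta_t\in\cE)\,\dd t.
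\]
Taking as initial state a maximizer $\eta'$ associated with $\eta\sim\pi$, we see that $\pi(Y)$ is negligible. Set $\cG_r=\{Y\leq\pi(Y)^{1/2}\}$. By Markov's inequality, $1-\pi(\cG_r)$ is negligible.

Now let $4r\leq R\leq5r$. From $x\in\Lambda_R$, follow the path which moves the coordinates $i=d,\dots,2$ in turn from $x_i$ to $x_i/5$, rounded towards zero. It then moves the first coordinate to $-r$ if $x_1\geq0$, and to $r$ otherwise. This path is self-avoiding and stays in $\Lambda_R$. Its last $r$ sites form a segment of $\Lambda_r$ not containing $x$. Each site lies on at most $Cr$ of these paths, since a site on the $i$-th leg determines every coordinate of $x$ other than $x_i$ up to nine choices. By \eqref{eq:lsi}, \eqref{eq:convex} and Lemma~\ref{lem:path},
\[
H_R\leq C\sum_{x\in\Lambda_R}\cV_x(f_{\Lambda_{R+1}})\leq CrI_{R+1}+Cr^d\,\PP(\eta_t\in\cE).
\]
Using $H_R\leq CR^d$ for $R>5r$, we get
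\[
\wh H_{4r}\leq Cr\wh I_{4r}+Cr^{d+1}\big(\PP(\eta_t\in\cE)+\e^{-r/L}\big).
\]
As $L^2\gg r$, inequality \eqref{eq:DG} becomes, for large $r$,
\[
\partial_t\wh H_{4r}\leq-\frac cr\,\wh H_{4r}+Cr^d\big(\PP(\eta_t\in\cE)+\e^{-r/L}\big).
\]
Initially $\wh H_{4r}\leq Cr^{d+1}$. If $\eta_0\in\cG_r$, the time integral of the last term over $[0,2r^{3/2}]$ is negligible. So $H_{4r}$ is negligible on $[r^{3/2},2r^{3/2}]$, and Pinsker's inequality concludes.
\end{proof}

We can now control the burn-in period.

\begin{proposition}\label{prop:burn}
There are $\theta,v_0\in(0,1]$ such that, for all $\eta\neq\emptyset$, $z\in V$ and $t,k\geq0$,
\[
\PP_\eta\big(\xi_z(\eta_t)>k\big)\leq C\e^{-\theta k}\big(1+\e^{\theta(\xi_z(\eta)-v_0t)}\big).
\]
\end{proposition}

\begin{proof}
Tag an infected site. Whenever it heals, move the tag to an infected neighbour, which must exist. The number of jumps by time $t$ is dominated by a Poisson variable of mean $2dt$.

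Take $r_0$ large. By Lemma~\ref{lem:double}, for integers $\rho\in[r_0,n/40]$, a process started in $\cG_\rho$ is in $\cG_{2\rho}$ at time $\rho^{3/2}$ with probability at least $1-\rho^{-4}$. The event $\cG_{r_0}$ contains a non-empty pattern on $\Lambda_{2r_0}$. From any state infected at $0$, this pattern is produced at time $1$ with probability at least some $c_0>0$. Indeed, one can first infect the whole box, and then heal the unwanted sites in decreasing order of graph distance to an infected site of the pattern.

Let $s=2^jr_0$ and $r=2^{3j}r_0$, where $j$ is a large constant. Suppose $\xi_z(\eta)\geq20r$, which forces $n\geq40r$, and tag an infected site $x$ nearest to $z$. Perform successive trials. In each trial, centre the boxes at the position of the tag when the trial begins, and try to enter $\cG_{r_0},\cG_{2r_0},\dots,\cG_s$ in turn. A trial lasts a fixed time, at most $Cs^{3/2}$, and succeeds with conditional probability at least $c_0/2$. Except with probability $C\e^{-cs}$, one of the first $s$ trials succeeds, by time $Cs^{5/2}\leq r^{3/2}$, with a centre $x'\in B(x,r)$.

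From the first success, keep the centre $x'$, continue the doubling up to $\cG_r$, and apply Lemma~\ref{lem:double} once more. The length of this last stage can be chosen in $[r^{3/2},2r^{3/2}]$ so that the total time is a deterministic $T\leq Cr^{3/2}$. The box $B(x',4r)$ contains $r$ sites at distance at most $|x-z|-2r$ from $z$. Therefore
\[
Z=\max\big\{\xi_z(\eta_T)-\xi_z(\eta),\,-2r\big\}
\]
equals $-2r$ with probability at least $1-Cs^{-4}$. In all cases, $Z$ is at most the number of jumps of the tag. By Cauchy--Schwarz,
\[
\EE Z\leq-2r(1-Cs^{-4})+Cs^{-2}r^{3/2}\leq-r
\]
for $j$ large, since $r$ is of order $s^3$.

Fix such a $j$. The variable $Z$ has uniformly bounded exponential moments, so $\EE\,\e^{\theta Z}\leq1-\theta r+C\theta^2\leq\e^{-\theta}$ for some small $\theta>0$. Using the tag alone when $\xi_z(\eta)<20r$, we obtain
\[
P_T\e^{\theta\xi_z}\leq\e^{-\theta}\e^{\theta\xi_z}+C
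\]
on all non-empty states. Iterate, use the tag for the last incomplete time interval, and apply Markov's inequality. This gives the claim with $v_0=1/T$.
\end{proof}

After the burn-in, a box relaxes conditionally on its complement. Set $\kappa=1+4/v_0$.

\begin{proposition}\label{prop:refresh}
There is a negligible function $\varrho(r)$ with the following property. Let $B_1,\dots,B_m$ be boxes of radius $r\in[1,n]$, with union $B$. If $\eta$ meets every $B_i$, then for all $g$ with values in $[0,1]$,
\[
\big|P_{\kappa r}\,g(\eta)-P_{\kappa r}\pi_B\,g(\eta)\big|\leq m\varrho(r).
\]
\end{proposition}

\begin{proof}
Since $\pi_B=\pi_{B_1}\cdots\pi_{B_m}$, a telescoping sum reduces the claim to $m=1$ and $B=\Lambda_r$. We may assume $r$ large. By Pinsker's inequality, it suffices to show that $J_{\lfloor r\rfloor}$ is negligible at time $\kappa r$; we omit integer parts. Let $L=\sqrt r$ and $\wh J=\sum_{j\geq0}\e^{-j/L}J_{r+j}$, and put
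\[
\omega(y)=\sum_{j\geq0}\e^{-j/L}\mathbf 1_{\{y\in\Lambda_{r+j}\}}=\frac{\e^{-(|y|-r)_+/L}}{1-\e^{-1/L}}.
\]
By \eqref{eq:lsi} and \eqref{eq:J},
\begin{equation}\label{eq:Jhat}
\wh J\leq C\sum_y\omega(y)\cV_y(f),\qquad\partial_t\wh J\leq-4\sum_y\omega(y)\cD_y(f)+\frac CL\sum_y\omega(y)\cV_y(f).
\end{equation}
Let $\ell=\lfloor r^{1/(4d)}\rfloor$ and $Q_y=y+[1,2\ell+1]\times[0,2\ell]^{d-1}$. Apply Lemma~\ref{lem:path} to a path which starts at $y$ and then snakes through all of $Q_y$. As $\omega$ varies by a bounded factor along this path,
\[
\sum_y\omega(y)\cV_y(f)\leq Cr^{1/4}\sum_y\omega(y)\cD_y(f)+\sum_y\omega(y)\PP_\eta(\eta_t\cap Q_y=\emptyset).
\]
For $t\geq4r/v_0$, the last sum is negligible. Indeed, its probabilities are at most $C\e^{-\theta\ell}$ for $y\in\Lambda_{2r}$ by Proposition~\ref{prop:burn}, and the other $y$ have negligible total weight. Since $r^{1/4}\ll L$, \eqref{eq:Jhat} shows that $\partial_t\wh J$ is at most $-cr^{-1/4}\wh J$ plus a negligible term. Integrate over $[4r/v_0,\kappa r]$, starting from $\wh J\leq Cr^{d+1}$.
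\end{proof}

\section{The avoidance probabilities}\label{sec:avoid}

Let $\mu_A$ be the law under which the sites of $A$ are independent Bernoulli$(q)$ and all other sites are healthy. We study
\[
F_t(A,D)=\PP_{\mu_A}(\eta_t\cap D=\emptyset).
\]

\begin{lemma}\label{lem:restart}
The function $1-F_t$ is increasing and subadditive in each of its two set arguments, and
\begin{equation}\label{eq:outer}
F_{t+s}(A,D)\geq F_t(A,V\setminus A')\,F_s(A',D)\qquad\text{for all }A'.
\end{equation}
Moreover, if $B_1,\dots,B_m$ are boxes of radius $r\in[1,n]$ with union $B$, then
\begin{gather}
F_{t+\kappa r+s}(A,D)\leq F_s(B,D)+\sum_{i=1}^mF_t(A,B_i)+m\varrho(r),\label{eq:R1}\\
\PP_{\mu_A}\big(\eta_t\text{ meets every }B_i,\ \eta_{t+\kappa r+s}\cap D=\emptyset\big)\leq2^mF_s(B,D)+m\varrho(r).\label{eq:R2}
\end{gather}
Finally, if $\sigma$ meets $B_1$ and $\Gamma(\sigma)=\max\{1,p/q\}^{\#\sigma}$, then
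\begin{equation}\label{eq:R3}
\PP_\sigma(\eta_{\kappa r+s}\cap D=\emptyset)\leq\Gamma(\sigma)F_s(B_1,D)+\varrho(r).
\end{equation}
\end{lemma}

\begin{proof}
For $S\subset V$, let $\psi_S=\prod_{x\in S}(1-\eta(x)/q)$. Let $\cC$ be the convex hull of these functions. Since $\chi_{\{y\}}=p+q\psi_{\{y\}}$,
\[
\chi_D\psi_S=\chi_D\psi_{S\setminus D}=\sum_{R\subset D}q^{\#R}p^{\#(D\setminus R)}\psi_{(S\setminus D)\cup R}\in\cC.
\]
Both rates in \eqref{eq:rates} have the form $c_x=\sum_N(1-\chi_N)$, for a family of sets $N$ depending on $x$. Also $\pi_A\psi_S=\psi_S\mathbf 1_{\{S\cap A=\emptyset\}}$. Hence
\begin{equation}\label{eq:dual}
\cL\psi_S=-\sum_{x\in S}c_x\psi_S=\sum_{x\in S}\sum_N\big(\chi_N\psi_S-\psi_S\big).
\end{equation}
So $\cL$ acts on the family $(\psi_S)$ as the generator of a Markov chain on sets, and $P_t$ preserves $\cC$. In particular,
\[
g:=P_s\chi_D=\sum_Sa_S\psi_S
\]
for some probability vector $(a_S)$. As $\mu_A(\psi_S)=\mathbf 1_{\{S\cap A=\emptyset\}}$, we have $F_s(A,D)=\sum_{S\cap A=\emptyset}a_S$. This gives monotonicity and subadditivity in $A$. In $D$ they are immediate.

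The law $\mu=\mu_AP_t$ maps $\cC$ into $[0,1]$. Thus $\mu(g)\geq\mu(\pi_{A'}g)$. The function $\pi_{A'}g$ is non-negative, and equals $F_s(A',D)$ on $\{\eta\subset A'\}$. This proves \eqref{eq:outer}.

Next, let $\nu$ be a positive measure of mass at most $1$ such that $\nu(\psi_S)\leq\Gamma$ for all $S$. Then
\[
\nu(P_{\kappa r}\pi_Bg)=\sum_{S\cap B=\emptyset}a_S\,\nu(P_{\kappa r}\psi_S)\leq\Gamma F_s(B,D).
\]
By Proposition~\ref{prop:refresh},
\[
\nu(P_{\kappa r}g)\leq\Gamma F_s(B,D)+\sum_i\nu(\chi_{B_i})+m\varrho(r).
\]
For \eqref{eq:R1}, take $\nu=\mu$ and $\Gamma=1$. For \eqref{eq:R2}, take $\nu=\mu\cdot\prod_i(1-\chi_{B_i})$. Expanding the product writes $\nu(\psi_S)$ as a signed sum of $2^m$ numbers in $[0,1]$, so we may take $\Gamma=2^m$. For \eqref{eq:R3}, take $m=1$ and $\nu=\delta_\sigma$.
\end{proof}

Until the end of Section~\ref{sec:shape}, $V=\Z^d$. Suppose that $A_i\cup D_i\subset B(w_i,R)$ for $1\leq i\leq m$, where $R\geq1$, and that $|w_i-w_j|>2(R+\bar vs)$ for $i\neq j$. By finite speed of propagation, each event $\{\eta_s\cap D_i=\emptyset\}$ is approximated by an event depending only on the initial state and the clocks in $B(w_i,R+\bar vs)$. These events are independent, so
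\begin{equation}\label{eq:indep}
F_s\Big(\bigcup_iA_i,\bigcup_iD_i\Big)\leq\prod_iF_s(A_i,D_i)+CmR^d\e^{-s}.
\end{equation}
We define
\[
\varphi(t,x,r)=F_t\big(B(0,r),B(x,r)\big)
\]
and
\[
K=\Big\{z\in\R^d,\ \lim_{t\to\infty}\varphi(t,tz,\eps t)=0\text{ for all }\eps>0\Big\}.
\]
Since $F_t$ decreases in both sets, moving $z$ by $o(1)$ does not affect this limit condition. We use this to absorb rounding errors.

\begin{lemma}\label{lem:K}
The set $K$ is compact and convex, is invariant under permutations and sign changes of the coordinates, and contains $\{|z|\leq v_0\}$.
\end{lemma}

\begin{proof}
Closedness and invariance follow from the last remark, and boundedness from finite speed of propagation. Under $\mu_{B(0,\eps t)}$ there is an infection in $B(0,\sqrt t)$ with high probability, so Proposition~\ref{prop:burn} gives the last claim. Finally, let $z=\alpha z_1+(1-\alpha)z_2$ with $z_1,z_2\in K$ and $0<\alpha<1$. Apply \eqref{eq:R1} with $m=1$, $B_1=B(\alpha tz_1,\eps t)$, and times $\alpha t$ and $(1-\alpha)t$. It gives $\varphi(t',tz,\eps t)\to0$ for $t'=(1+\kappa\eps)t$. Hence $\varphi(t',t'z,C\eps t')\to0$ for every $\eps>0$, and $z\in K$.
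\end{proof}

The next lemma shows that a small failure probability at one scale can be removed, at a cost in speed which is a power of that probability. We run many parallel attempts. At each step only few of them can fail, however the failures at different steps are correlated.

\begin{lemma}\label{lem:boost}
There are constants $\Delta,\beta_0,s_0>0$ with the following property. Suppose that $x\in\Z^d$, $s\geq s_0$, $\sqrt s\leq r\leq s$, $s^{-1/2}\leq\beta\leq\beta_0$ and $\varphi(s,x,r)\leq\beta$. Let
\[
\lambda=\frac{1-\Delta\beta^{1/3}}{1+\kappa r/s}.
\]
Then
\begin{equation}\label{eq:boost}
\varphi\big(t,\lambda tx/s,t^{3/4}\big)\leq t^{-1/2}\qquad\text{for all }t\in[s^2,s^4],
\end{equation}
and $\lambda x/s$ is within distance $Cs^{-1/3}$ of $K$.
\end{lemma}

\begin{proof}
We take $\beta_0\leq1/2$, so that $|x|\leq(\bar v+3)s$ by finite speed of propagation. Permuting the coordinates, assume that $|x_1|=|x|$. Let $e_2$ be the second coordinate vector, and set
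\[
s'=s+\kappa r,\quad k=\lfloor t/s'\rfloor,\quad m=\lceil\log^2s\rceil,\quad W=\lceil m\beta^{-1/3}\rceil,\quad b=\lfloor v_0s\rfloor.
\]
Note that $k\leq s^3$, $W=o(k)$ and $Ws=o(t^{3/4})$ as $s\to\infty$, uniformly in the other parameters. For $1\leq i\leq W$ and $0\leq\ell\leq k+1$, let $w(i,\ell)=\ell x+ibe_2$. We call $i$ the line and $\ell$ the level. Looking at the first two coordinates, we see that
\[
|w(i,\ell)-w(i',\ell')|\geq|i-i'|\,b/2.
\]
Start the process from $\mu_{B(0,t^{3/4})}$. Say that $(i,\ell)$ is \emph{occupied at step $j$} if $\eta_{js'}$ meets $B(w(i,\ell),r)$. Consider the following two events.
\begin{enumerate}[(i)]
\item All $(i,0)$ are occupied at step $0$. Whenever $(i,\ell)$ is occupied at a step $j<k$, every $(i',\ell)$ with $|i'-i|\leq1$ is occupied at step $j+1$.
\item There is no step $j<k$ and no admissible family $(i_a,\ell_a)_{a=1}^m$ such that every $(i_a,\ell_a)$ is occupied at step $j$ and no $(i_a,\ell_a+1)$ is occupied at step $j+1$.
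\end{enumerate}
Here \emph{admissible} means that $0\leq\ell_a\leq k$, $i_{a+1}-i_a\geq\Delta$ and $|\ell_{a+1}-\ell_a|\leq i_{a+1}-i_a$.

Since $b+r\leq v_0s'$, Proposition~\ref{prop:burn} and a union bound show that (i) fails with probability negligible in $s$.

For (ii), choose the integer $\Delta$ so large that \eqref{eq:indep} applies to the boxes $B(w(i_a,\ell_a),r)$ and their translates by $x$. By \eqref{eq:R2}, a given step and a given admissible family violate (ii) with probability at most $(2\beta)^m$ plus a term negligible in $s$. Choose first the lines, then $\ell_1$, then the level increments. By the inequality of arithmetic and geometric means, the number of admissible families is at most
\[
\binom Wm(k+1)\Big(\frac{3W}{m-1}\Big)^{m-1}\leq(k+1)\big(C\beta^{-2/3}\big)^m\leq\e^{C\log^3s}.
\]
So (ii) fails with probability at most $k(k+1)(C\beta^{1/3})^m$ plus a negligible term. Choose $\beta_0$ so that $C\beta_0^{1/3}\leq1/2$ and $\Delta\beta_0^{1/3}\leq1/2$. Then this probability is $o(s^{-2})$.

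On the intersection of (i) and (ii), define heights as follows. Let $h_i(0)=0$. Say that line $i$ \emph{fails} at step $j$ if $(i,h_i(j)+1)$ is not occupied at step $j+1$. Put
\[
h_i(j+1)=\begin{cases}\max_{|i'-i|\leq1}h_{i'}(j)&\text{if line $i$ fails at step $j$,}\\ h_i(j)+1&\text{otherwise.}\end{cases}
\]
By induction and (i), the pair $(i,h_i(j))$ is occupied at step $j$, each height increases by $0$ or $1$ per step, and neighbouring heights differ by at most $1$. For the last point, note that for $|i-i'|=1$,
\[
h_{i'}(j+1)\leq h_{i'}(j)+1\leq h_i(j+1)+1.
\]
If $\Delta m$ lines failed at the same step, then $m$ of them, with their heights, would form an admissible family violating (ii). So the average height increases by at least $1-\Delta m/W\geq1-\Delta\beta^{1/3}$ at every step. It follows that
\[
h_1(k)\geq\ell_\star:=\big\lfloor(1-\Delta\beta^{1/3})k\big\rfloor-W\geq0,
\]
and so $(1,\ell_\star)$ is occupied at some step $j\leq k$. Now $|w(1,\ell_\star)-\lambda tx/s|+r\leq CWs\leq t^{3/4}/3$. Apply Proposition~\ref{prop:burn} at each of the times $js'$. It shows that the probability that $(1,\ell_\star)$ is occupied at some step, but $\eta_t$ avoids $B(\lambda tx/s,t^{3/4})$, is negligible. This proves \eqref{eq:boost}.

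To obtain the last claim, iterate. Let $\tau_j=s^{2^j}$, $x^{(0)}=x$ and $\lambda_0=\lambda$. Let $x^{(j+1)}$ be the rounding of $\lambda_j\tau_{j+1}x^{(j)}/\tau_j$, where for $j\geq1$ the number $\lambda_j$ corresponds to the parameters $(s,r,\beta)=(\tau_j,\tau_j^{3/4},\tau_j^{-1/2})$. By \eqref{eq:boost} and induction, the hypotheses hold at every scale $\tau_j$. Since $1-\lambda_j\leq C\tau_j^{-1/6}$ for $j\geq1$, the velocities $x^{(j)}/\tau_j$ converge to some $z$ with $|z-\lambda x/s|\leq Cs^{-1/3}$. The intervals $[\tau_j^2,\tau_j^4]$ cover $[s^2,\infty)$. So \eqref{eq:boost} gives $\varphi(t,tz+o(t),t^{3/4})\to0$, and $z\in K$.
\end{proof}

We now show that velocities outside $K$ are not attained even with a small fixed probability. Otherwise, $M$ independent attempts would yield a gain of order $M^{-2}$ in speed, with a failure probability exponentially small in $M$. Lemma~\ref{lem:boost} would then enlarge $K$.

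\begin{proposition}\label{prop:zero-one}
For every $z\notin K$ there is $\eps>0$ such that $\lim_{t\to\infty}\varphi(t,tz,\eps t)=1$.
\end{proposition}

\begin{proof}
We first choose a tangent ball. Let $\alpha_0\in(0,1)$ be such that $\alpha_0z\in\partial K$. For $0<\alpha<\alpha_0$, the point $\alpha z$ is interior to $K$. Let $\rho$ be its Euclidean distance to $\partial K$, attained at $y=\alpha z+\rho u$ with $\|u\|_2=1$. A supporting hyperplane of $K$ at $y$ is tangent to the Euclidean ball of centre $\alpha z$ and radius $\rho$. Therefore
\begin{equation}\label{eq:support}
K\subset\{w,\ \langle w,u\rangle\leq a\},\qquad\text{where }a=\langle y,u\rangle\geq v_0.
\end{equation}
Take $\alpha$ so close to $\alpha_0$ that $\rho<(1-\alpha_0)v_0$. Then $\langle z,u\rangle=(a-\rho)/\alpha>a$. Put $\gamma=\langle z,u\rangle-a$. Since the ball lies in $K$, for every $N>0$,
\begin{equation}\label{eq:ball}
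\langle\zeta,u\rangle\leq-\gamma/4\ \text{ and }\ \|\zeta\|_2^2\leq\rho\gamma N/2\quad\Longrightarrow\quad y+\zeta/N\in K.
\end{equation}

Let $\eps=\min\{1/(3\kappa),\gamma/(24\kappa a)\}$. Suppose that the conclusion fails for this $\eps$. Then there is $\delta\in(0,1)$ such that $\varphi(s,sz,\eps s)\leq1-\delta$ along a sequence $s\to\infty$. All limits below are taken along this sequence, and $r=\eps s$.

As $d\geq2$, there is a Euclidean unit vector $u'$ orthogonal to $u$. For an integer $M$ and $1\leq i\leq M$, let
\[
\zeta_i=i\Delta'u'-\tfrac\gamma4u,\qquad\zeta_i'=y-z+\tfrac\gamma4u-\zeta_i,
\]
where $\Delta'$ is a large constant depending on $z$. We have $\langle\zeta_i,u\rangle=-\gamma/4$ and $\langle\zeta_i',u\rangle=-\gamma/2$. By \eqref{eq:ball}, all the points $y+\zeta_i/N$ and $y+\zeta_i'/N$ belong to $K$ for $N=C_1M^2$, where $C_1$ does not depend on $M$.

Let $B_i=B(s(Ny+\zeta_i),r)$, and let $D_i$ be its translate by the rounding of $sz$. Let $x$ be the rounding of $s\big((2N+1)y+\tfrac\gamma4u\big)$. The displacement from the centre of $D_i$ to $x$ is $s(Ny+\zeta_i')+O(1)$. By the definition of $K$,
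\begin{equation}\label{eq:legs}
F_{Ns}\big(B(0,r),B_i\big)\to0\qquad\text{and}\qquad F_{Ns}\big(D_i,B(x,r)\big)\to0
\end{equation}
for each $i$. If $\Delta'$ is large enough, \eqref{eq:indep} gives $F_s(\bigcup_iB_i,\bigcup_iD_i)\leq(1-\delta)^M+o(1)$. By \eqref{eq:R1} and \eqref{eq:legs},
\[
F_{Ns+\kappa r+s}\Big(B(0,r),\bigcup_iD_i\Big)\leq(1-\delta)^M+o(1).
\]
Now apply \eqref{eq:R2}, with $m=1$, to each box $D_i$, and sum over $i$. With $s_1=(2N+1)s+2\kappa r$, we obtain from \eqref{eq:legs} that
\[
\varphi(s_1,x,r)\leq(1-\delta)^M+o(1)\leq\beta:=2(1-\delta)^M
\]
for large $s$.

For any fixed large $M$, Lemma~\ref{lem:boost} applies to $(s_1,x,r,\beta)$ once $s$ is large. Letting $s\to\infty$ and using that $K$ is closed, we find
\[
\big(1-\Delta\beta^{1/3}\big)\,\frac{(2N+1)y+\gamma u/4}{2N+1+3\kappa\eps}\in K.
\]
By the choice of $\eps$, the inner product of this point with $u$ is at least
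\[
\big(1-\Delta\beta^{1/3}\big)\Big(a+\frac\gamma{8(2N+2)}\Big).
\]
Here $N=C_1M^2$, whereas $\beta$ decays exponentially in $M$. For $M$ large this quantity exceeds $a$, contradicting \eqref{eq:support}.
\end{proof}

\section{Proof of Theorem \ref{thm:shape}}\label{sec:shape}

Let $K$ be as above. Its geometric properties are given by Lemma~\ref{lem:K}.

We begin with the outer bound. Let $z\notin K$, and let $\eps_z$ be given by Proposition~\ref{prop:zero-one}. Under $\mu_\sigma$, the initial state equals $\sigma$ with probability $q^{\#\sigma}$. For large $t$ we have $\sigma\subset B(0,\eps_zt)$, so by the monotonicity in Lemma~\ref{lem:restart},
\[
\PP_\sigma\big(\eta_t\text{ meets }B(tz,\eps_zt)\big)\leq q^{-\#\sigma}\big(1-\varphi(t,tz,\eps_zt)\big)\longrightarrow0.
\]
Remove from $\{|z|\leq2\bar v\}$ the interior of $(1+\eps)K$. What remains is a compact set disjoint from $K$, and it is covered by finitely many open cubes of centre $z\notin K$ and radius $\eps_z/2$. By finite speed of propagation, with high probability there is no infection outside $B(0,2\bar vt)$. The first assertion follows.

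For the inner bound, choose $\delta>0$ with $(1-\eps)(1+2\kappa\delta)\leq1$. Write $t=s+2\kappa r$ with $r=\delta s$, so that $(1-\eps)tK\subset sK$. Choose $z_1,\dots,z_m\in K$, independently of $s$, such that the boxes $B_i=B(sz_i,r)$ cover $\Z^d\cap sK$ for large $s$. By \eqref{eq:R3},
\[
\PP_\sigma(\eta_{\kappa r+s}\cap B_i=\emptyset)\leq\Gamma(\sigma)\,\varphi(s,sz_i,\delta s)+\varrho(r)\longrightarrow0.
\]
Apply Proposition~\ref{prop:refresh} during the remaining time $\kappa r$. If $g$ takes values in $[0,1]$ and depends only on the sites of $B=\bigcup_iB_i$, then $\pi_Bg=\pi(g)$, and
\[
\big|\EE_\sigma g(\eta_t)-\pi(g)\big|\leq\sum_{i=1}^m\PP_\sigma(\eta_{\kappa r+s}\cap B_i=\emptyset)+m\varrho(r).
\]
The right-hand side does not depend on $g$ and tends to $0$. This proves the second assertion.\qed

\section{Proof of Theorem \ref{thm:cutoff}}\label{sec:cutoff}

Now $V=\T_n$, and $F$ refers to the torus while $\varphi$ still refers to $\Z^d$. The stationary law is within distance $p^{n^d}$ of $\pi$, so we may measure distances to $\pi$. Let $\|\cdot\|_K$ be the norm with unit ball $K$. By Lemma~\ref{lem:K}, it is non-decreasing in the absolute value of each coordinate, and $t_\star=\|(\frac12,\dots,\frac12)\|_K$.

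We cut time into $k$ steps of length $s\leq t_\star n/k$, with $s$ proportional to $n$. The integer $k$ is fixed and so large that $10(\bar v+3)s\leq n$. By finite speed of propagation, for boxes of radius at most $s$ whose centres are within distance $(\bar v+3)s$, the values of $F_s$ on $\T_n$ and on $\Z^d$ differ by $o(1)$.

For the upper bound, let $s=t_\star n/k$ and $r=\delta s$, with $\delta\in(0,1)$. By translation, assume $0\in\sigma$. Fix $w\in[-\frac12,\frac12]^d$. Then $z=w/t_\star\in K$. Let $x$ be the rounding of $sz$, so that $|kx-nw|\leq k$. Applying \eqref{eq:R1} $k-1$ times, with the boxes $B(jx,r)$, gives
\[
F_{ks+(k-1)\kappa r}\big(B(0,r),B(kx,r)\big)\longrightarrow0.
\]
By \eqref{eq:R3}, the probability under $\PP_\sigma$ that $B(kx,r)$ is healthy at time $k(s+\kappa r)$ is at most $\Gamma(\sigma)\,o(1)$, where $o(1)$ does not depend on $\sigma$. A fixed finite set of points $w$ yields boxes that cover the torus. Proposition~\ref{prop:refresh}, with $B=V$, then gives
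\[
\dd_\sigma\big(ks+(k+1)\kappa r\big)\leq\Gamma(\sigma)\,o(1).
\]
This time is at most $(1+2\kappa\delta)t_\star n$, the number $\delta$ is arbitrary, and $\dd_\sigma$ is non-increasing. Now $\Gamma(\{0\})$ is a constant, and if $q\geq1/2$ then $\Gamma(\sigma)=1$ for all $\sigma$. This proves both upper bounds.

For the lower bound, let $\eps<1/2$ and $s=(1-2\eps)t_\star n/k$. Let $A_j$ be the image in $\T_n$ of $\Z^d\cap(1+\eps)jsK$, so that $A_0=\{0\}$. By Proposition~\ref{prop:zero-one}, monotonicity and compactness, there is $\delta\in(0,1)$ such that $\varphi(s,sz,\delta s)\to1$ uniformly on
\[
\big\{z,\ \|z\|_K\geq1+\eps,\ |z|\leq\bar v+3\big\}.
\]
If $x\in A_j$ and $x'\notin A_{j+1}$, then every lift of $x'-x$ to $\Z^d$ lies outside $(1+\eps)sK$. It follows that $F_s(B(x,\delta s),B(x',\delta s))\to1$ uniformly over such pairs; when $|x-x'|>(\bar v+3)s$, this is just finite speed of propagation.

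Cover each of $A_j$ and $V\setminus A_{j+1}$ by a bounded number of boxes of radius $\delta s$ centred in that set. Monotonicity and subadditivity of $1-F_s$ yield $F_s(A_j,V\setminus A_{j+1})\to1$. By \eqref{eq:outer},
\[
F_{ks}(\{0\},V\setminus A_k)\geq\prod_{j=0}^{k-1}F_s(A_j,V\setminus A_{j+1})\longrightarrow1.
\]
Since $\mu_{\{0\}}$ gives mass $q$ to the state $\{0\}$, we get $\PP_{\{0\}}(\eta_{ks}\subset A_k)\to1$.

The set $A_k$ is contained in the image of $(1-\eps)t_\star nK$. It therefore misses the box of radius $\eps n/4$ centred at $(\frac n2,\dots,\frac n2)$ when $n$ is large. Under $\pi$, this box contains an infection with probability tending to $1$. Hence $\dd_{\{0\}}((1-2\eps)t_\star n)\to1$. As $\eps$ is arbitrary and $\dd\geq\dd_{\{0\}}$, both lower bounds follow.\qed

\end{document}
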